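\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}

\title{On separation, rapid decay and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finitely generated group whose separation profile is $O(n^\alpha)$ for some $\alpha<1$ is shown to have the rapid decay property. Every infinite Kazhdan group is shown to have separation profile at least $cn^{1/2+\epsilon}$, and a fixed point property on $L^p$ gives the exponent $1-1/p$. We also answer a question of Benjamini, Schramm and Tim\'ar: no unbounded bound on the profile forces a nonamenable graph to carry a nonconstant harmonic function.
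\end{abstract}

\section{Introduction}

A planar graph with $n$ vertices can be halved by deleting $O(\sqrt n)$ of them \cite{LT1}. Benjamini, Schramm and Tim\'ar \cite{BST} turned estimates of this kind into an invariant of infinite graphs. The {\it separation profile} $\sep_G(n)$ is the number of vertices one may have to delete in order to halve a subgraph of $G$ with at most $n$ vertices. Up to constants it is the same for all Cayley graphs of a group, and it is monotone under regular maps, in particular under coarse embeddings. Precise definitions are in Subsection~\ref{s.def}.

The profile is now known for many groups \cite{Hu,HMT1,HMT2}. Call it {\it strongly sublinear} if it is $O(n^\alpha)$ for some $\alpha<1$. This is the case for nilpotent groups, for hyperbolic groups, and for the product of one of each \cite{HMT2}. It is also the case for bounded degree graphs that exclude a minor \cite{AST} or can be sphere packed in $\R^d$ \cite{MTTV}.

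We are interested in the opposite direction. What does such a bound say about a group of which nothing else is assumed? Earlier answers concern profiles below $\log n$ \cite{BST,HM1}, or special classes such as solvable, amenable or hyperbolic groups \cite{GL,Te,HM2}. We give two answers that hold for all finitely generated groups. Both are analytic.

\begin{theorem}\label{t.rd}
A finitely generated group $\Gamma$ with strongly sublinear separation has the rapid decay property. More precisely, if $\sep_\Gamma(n)=O(n^{1-1/d})$ with $d\ge1$, then there is a $C$ such that
$$
\|u*F\|_2\le C(1+r)^{3d+7}\,\|u\|_2\,\|F\|_2
$$
for every $u\in\ell^2(\Gamma)$ and every $F$ supported in the ball of radius $r$.
\end{theorem}

Rapid decay was discovered by Haagerup \cite{Ha} for free groups. It was extended to groups of polynomial growth and to hyperbolic groups by Jolissaint \cite{Jo} and de la Harpe \cite{dH}, and it is a main ingredient in work on the Novikov and Baum--Connes conjectures \cite{CM,La}. See \cite{Ch} for a survey. The usual geometric criteria for it ask for a structure that is invariant under the group. The hypothesis of Theorem~\ref{t.rd} involves only the unlabelled finite subgraphs of a Cayley graph, so it is inherited through quasi-isometries and regular maps. For instance, every group that coarsely embeds in a hyperbolic group has rapid decay.

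An amenable group has rapid decay exactly when it has polynomial growth \cite{Jo}. So the theorem extends to all groups the results of Gournay and Le Coz \cite{GL} and of Tessera \cite{Te}, which derive polynomial growth from small separation in the solvable and amenable settings.

Kazhdan groups were singled out in \cite{BST} as possible examples of linear separation. Some Kazhdan groups are hyperbolic, so their profile need not be close to linear. But it always exceeds the Lipton--Tarjan bound by a power, and it does so at every scale.

\begin{theorem}\label{t.kazhdan}
Let $\Gamma$ be an infinite finitely generated group.
\begin{enumerate}
\item If $\Gamma$ has property {\rm(T)}, then there are $c,\epsilon>0$ such that $\sep_\Gamma(n)\ge c\,n^{1/2+\epsilon}$ for all $n$.
\item If $1<p<\infty$ and every affine isometric action of $\Gamma$ on an $L^p$ space has a fixed point, then $\sep_\Gamma(n)\ge c\,n^{1-1/p}/(\log n)^4$ for some $c>0$ and all $n\ge2$.
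\end{enumerate}
\end{theorem}

Thus no infinite Kazhdan group maps regularly into $\HH^3$, into $\HH^2\times\R$, or into a bounded degree graph that excludes a minor. The closest earlier results are for hyperbolic groups. Bourdon and Pajot \cite{BP} construct fixed point free actions on $\ell^p$ when $p$ exceeds the conformal dimension $Q$ of the boundary. Since such a group has profile $O(n^{1-1/Q+\epsilon})$ for every $\epsilon>0$ \cite{HMT2}, part 2 is a version of their theorem, with the same threshold, for groups that have no boundary. Hume and Mackay \cite{HM2} proved a lower bound $n^\alpha$, with $\alpha>0$ depending on the group, for non-Fuchsian hyperbolic groups that do not split over elementary subgroups.

Section~\ref{s.hubs} contains the combinatorial core of Theorem~\ref{t.rd}. We give heights to the vertices of a graph with small separators in such a way that, from any starting point, only polynomially many vertices can be the top of a path of length $r$. Section~\ref{s.rd} deduces rapid decay. Section~\ref{s.T}, which is independent of these two, proves Theorem~\ref{t.kazhdan}. The last section answers Question~1.2 of \cite{BST}, on harmonic functions, in the negative. Some questions that remain open are raised along the way.

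\subsection{Some definitions}\label{s.def}

All graphs are simple and have degrees at most $\Delta$, where $\Delta\ge2$. We write $|H|$ for the number of vertices of $H$. A finitely generated group is identified with a Cayley graph, whose edges are the pairs $\{x,xs\}$ with $s$ in a finite symmetric generating set.

\medskip\noindent{\bf Definition.}
For a finite graph $H$, let $\cut(H)$ be the least size of a vertex set $Z$ such that all components of $H-Z$ have at most $|H|/2$ vertices. The {\bf separation profile} of $G$ is
$$
\sep_G(n)=\max\{\cut(H): H\subset G,\ |H|\le n\}.
$$

A map between bounded degree graphs is {\bf regular} if it is Lipschitz and its fibres have bounded size. If $G$ maps regularly to $G'$, then $\sep_G(n)\le C\sep_{G'}(Cn)$ for some $C$ \cite{BST}. A manifold of bounded geometry stands for a graph quasi-isometric to it.

\medskip\noindent{\bf Definition.}
For $0<\epsilon\le1$, let $N_G(\epsilon)\in[1,\infty]$ be the least $q$ such that every finite subgraph $H\subset G$ has a vertex set $Z$, with $|Z|\le\epsilon|H|$, for which all components of $H-Z$ have at most $q$ vertices.

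\medskip
The next lemma goes back to Lipton and Tarjan \cite{LT2}.

\begin{lemma}\label{l.frag}
If $\sep_G(n)\le C_0n^{1-1/d}$ for all $n$, then $N_G(\epsilon)\le C\epsilon^{-d}$, where $C$ depends only on $C_0$ and $d$.
\end{lemma}

\begin{proof}
Given $H$ and $q$, keep halving components that have more than $q$ vertices. The components that get halved and have size in $(2^jq,2^{j+1}q]$ are pairwise disjoint. So the number of deleted vertices is at most
$$
\sum_{j\ge0}\frac{|H|}{2^jq}\,C_0(2^{j+1}q)^{1-1/d}\le \frac{2C_0}{1-2^{-1/d}}\;q^{-1/d}\,|H|.\qedhere
$$
\end{proof}

\section{Heights and hubs}\label{s.hubs}

Measure height in a tree by minus the distance to a root. The highest point of a path of length $r$ that starts at $x$ is then one of $r+1$ ancestors of $x$. In this section we show that small separators are enough to produce a height function with a similar property.

\medskip\noindent{\bf Definition.}
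Let $h$ be an integer valued function on the vertices of a graph. A vertex $m$ is an {\bf $r$-hub} of $x$ if there is a path of length at most $r$ from $x$ to $m$ along which $h\le h(m)$.

\begin{theorem}\label{t.hubs}
There are $c,C>0$, depending only on $\Delta$, with the following property. For every $r\ge1$, every finite subgraph $H\subset G$ has a function $h:V(H)\to\Z$ for which each vertex has at most $Cr^6N_G(cr^{-3})$ $r$-hubs in $H$.
\end{theorem}

We will start with $h=0$ and raise the vertices that carry too much traffic. The difficulty is to show that this process stops. For that we need to know that few bundles of short paths can end in a given set without causing congestion.

\medskip\noindent{\bf Definition.}
A {\bf $(K,\ell)$-fan} is a family of $K$ paths, each with at most $\ell$ vertices, that have a common first vertex (the {\it root}) and $K$ distinct last vertices (the {\it tips}). The {\it load} $\mu(u)$ of the fan at a vertex $u$ is the fraction of its paths that contain $u$. So the root has load $1$, and $\sum_u\mu(u)\le\ell$.

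\begin{lemma}\label{l.fans}
Let $\ell\ge1$ and $D\ge15$ be integers. Suppose that $q=N_G\big(1/(900\ell^2D)\big)$ is finite, and put $K=500\ell qD^4$. Consider $T$ many $(K,\ell)$-fans in $G$, with distinct roots, whose loads satisfy $\sum_{j=1}^T\mu_j(u)\le2$ for every $u$. If all their tips lie in a set $X$, then $T\le2|X|/D$.
\end{lemma}

\begin{proof}
From each fan draw $D$ paths, uniformly and independently, and call them its {\it samples}. We will cut the union of the samples into small pieces, and show that the samples in a typical piece have mostly distinct tips.

Let $c(u)$ be the number of samples that contain $u$. Then
$$
\E\sum_uc(u)^2\le TD\ell+D^2\sum_u\Big(\sum_j\mu_j(u)\Big)^2\le3TD^2\ell .
$$
Hence, with probability at least $2/3$,
\begin{equation}\label{e.second}
\sum_uc(u)^2\le9TD^2\ell .
\end{equation}

Say that two fans {\it touch} if a sample of one meets a sample of the other. A set of $s\le q$ fans is {\it crowded} if it is connected under touching and its $sD$ samples have at most $s(D-3)$ distinct tips. We claim that a given fan $j_1$ belongs to some crowded set with probability at most $1/20$.

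A crowded set of size $s$ containing $j_1$ can be listed as $j_1,\dots,j_s$, in depth-first order along a spanning tree. For each $k\ge2$, some sample of $j_k$ meets some sample of its parent. There are at most $4^s$ shapes for the ordered tree, and at most $D^{2s}$ choices for the indices of the samples in these meetings. Fix the shape and the indices.

Given the samples of $j_1,\dots,j_{k-1}$, let $P$ be the prescribed sample of the parent of $j_k$. The probability that the prescribed sample of $j_k$ meets $P$, summed over all choices of a new fan $j_k$, is at most $\sum_{u\in P}\sum_j\mu_j(u)\le2\ell$. So the probability that all the meetings occur, summed over $j_2,\dots,j_s$, is at most $(2\ell)^s$.

The meetings involve fewer than $2s$ samples. Condition on these, and reveal the other samples of $j_1,\dots,j_s$ one at a time. Each repeats an earlier tip with conditional probability at most $sD/K$. If the set is crowded, at least $s$ of them do so. This has probability at most $\binom{sD}{s}(sD/K)^s\le(eqD^2/K)^s$. Altogether, the probability in the claim is at most
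$$
\sum_{s\ge1}\Big(\frac{8e\ell qD^4}{K}\Big)^s=\sum_{s\ge1}\Big(\frac{8e}{500}\Big)^s<\frac1{20}.
$$

By the claim, with probability at least $4/5$ at most $T/4$ fans belong to crowded sets. Fix an outcome in which both this and (\ref{e.second}) hold. Let $Y$ be the union of the samples, so that $|Y|\le TD\ell$. Choose $Z$ with $|Z|\le|Y|/(900\ell^2D)$ such that the components of $Y-Z$ have at most $q$ vertices. Call a sample {\it intact} if it avoids $Z$. By Cauchy--Schwarz, the number of samples that are not intact is at most
$$
\sum_{u\in Z}c(u)\le\Big(\frac{T}{900\ell}\cdot9TD^2\ell\Big)^{1/2}=\frac{TD}{10}.
$$

Join two fans if an intact sample of one meets an intact sample of the other, and consider the connected classes. The roots of a class with more than one member lie in one component of $Y-Z$, so each class has at most $q$ members. Each class is connected under touching, so the classes that are not crowded contain at least $3T/4$ fans. Intact samples from different classes are disjoint, and in particular have different tips. Counting the tips of intact samples gives
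$$
|X|\ge\frac{3T}{4}(D-3)-\frac{TD}{10}\ge\frac{TD}{2}.\qedhere
$$
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t.hubs}.}
Put $\ell=2r+1$, $A=2\Delta$ and $D=16A\ell$. We may assume that the number $q$ in Lemma~\ref{l.fans} is finite. Let $K$ be as in that lemma. Then $K\le Cr^5N_G(cr^{-3})$ for suitable $c$ and $C$.

We maintain a function $h\ge0$ on $V(H)$ that changes by at most $1$ along each edge, and counters $\lambda_i(u)$ for $i\ge0$ and $u\in V(H)$. Initially all of them are zero. An {\it $i$-fan} is a $(K,\ell)$-fan in $H$ that lies in $\{h\le i\}$ and whose root and tips have height exactly $i$. As long as there is an $i$-fan for some $i$, choose one and do the following.
\begin{enumerate}
\item Add its load to $\lambda_i$.
\item While some $u$ has $\lambda_i(u)\ge1$ and $h(u)\le i$, {\it lift} $u$. That is, replace $h$ by $\max\{h,\ i+1-\dist_H(u,\cdot)\}$.
\end{enumerate}
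The function $h$ never decreases, and it stays $1$-Lipschitz.

Consider the state after any number of steps. Let $T_i$ be the number of $i$-fans chosen so far, and let $X_i=\{h\ge i\}$. Once $\lambda_i(u)\ge1$, the vertex $u$ has height greater than $i$ and lies on no later $i$-fan. Hence $\lambda_i\le2$ everywhere, and the chosen $i$-fans have distinct roots. Their tips are still in $X_i$. By Lemma~\ref{l.fans},
$$
T_i\le2|X_i|/D .
$$

Now consider the potential $W=\sum_uA^{h(u)}$. The number of lifts caused by $i$-fans is at most $\sum_u\lambda_i(u)\le\ell T_i$. Each of them increases $W$ by at most $\sum_{k\ge0}\Delta^kA^{i+1-k}=2A^{i+1}$. Also $\sum_{i\ge0}A^i|X_i|\le2W$. Therefore
$$
W\le|H|+\sum_{i\ge0}2A^{i+1}\ell\cdot\frac{2|X_i|}{D}\le|H|+\frac{8A\ell}{D}\,W=|H|+\frac W2 .
$$
So $W\le2|H|$ at all times. Each step lifts the root of its fan and increases the integer $W$. Hence the process stops.

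For the final $h$, the $r$-hubs of a vertex $x$ have heights between $h(x)$ and $h(x)+r$. Two of them with the same height $i$ are joined, by way of $x$, by a walk of length at most $2r$ in $\{h\le i\}$. Since there is no $i$-fan, $x$ has fewer than $K$ hubs of height $i$. So it has at most $(r+1)K$ hubs in all.
\qed

\medskip\noindent{\bf Remark:}
Order the vertices by decreasing height. Then Theorem~\ref{t.hubs} bounds the weak colouring numbers of Kierstead and Yang \cite{KY}. Joret and Wood asked whether classes with strongly sublinear separators are exactly those whose weak colouring numbers grow polynomially; see \cite{ER}, where it is explained that the second property implies the first. The converse is false in general \cite{GKRSS}. By Lemma~\ref{l.frag} and Theorem~\ref{t.hubs}, it is true for bounded degree. Arranging a bounded degree graph in layers of geometrically varying weight is also an idea in Dvo\v r\'ak's work on fractional fragility \cite{Dv}.

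\section{Rapid decay}\label{s.rd}

The heights constructed above have no relation to the group structure. The point of this section is that none is needed. The argument follows the pattern of Haagerup's proof \cite{Ha} and of Sapir's centroid criterion \cite{Sa}, with hubs in the place of equivariant centroids.

Recall that $(u*F)(b)=\sum_\gamma u(b\gamma^{-1})F(\gamma)$.

\begin{lemma}\label{l.rd}
Suppose that every finite subgraph of $\Gamma$ has a height function for which each vertex has at most $k$ $r$-hubs. If $F$ is supported in the ball of radius $r$, then
$$
\|u*F\|_2\le k\sqrt{r+1}\;\|u\|_2\,\|F\|_2 .
$$
\end{lemma}

\begin{proof}
It suffices to bound
$$
\langle u*F,v\rangle=\sum_{a,\gamma}u(a)F(\gamma)v(a\gamma)
$$
for nonnegative, finitely supported $u$, $v$ and $F$. For each $\gamma$ in the support of $F$, fix a geodesic $P_\gamma$ from the identity to $\gamma$. Let $H$ be the union of the paths $aP_\gamma$, over the pairs $(a,\gamma)$ that contribute to the sum. Take a height function on $H$ as in the hypothesis.

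For each contributing pair choose a highest vertex $m(a,\gamma)$ of $aP_\gamma$. It is an $r$-hub of both $a$ and $a\gamma$. Let $u_m$ and $v_m$ be the restrictions of $u$ and $v$ to the vertices of $H$ that have $m$ as an $r$-hub.

Fix $m$, and consider the pairs with $m(a,\gamma)=m$. Each $\gamma$ occurs in at most $r+1$ of them, because $a^{-1}m$ is a vertex of $P_\gamma$. Moreover, a pair is determined by $(a,a\gamma)$. By Cauchy--Schwarz, these pairs contribute at most
$$
\Big(\sum F(\gamma)^2\Big)^{1/2}\Big(\sum u_m(a)^2v_m(a\gamma)^2\Big)^{1/2}\le\sqrt{r+1}\,\|F\|_2\,\|u_m\|_2\,\|v_m\|_2 .
$$
Finally, $\sum_m\|u_m\|_2^2\le k\|u\|_2^2$, and likewise for $v$. Summing over $m$ and applying Cauchy--Schwarz again gives $\langle u*F,v\rangle\le k\sqrt{r+1}\,\|F\|_2\|u\|_2\|v\|_2$.
\end{proof}

For a free group one can take $k=r+1$, and the lemma gives Haagerup's bound $(r+1)^{3/2}$.

\medskip\noindent{\bf Proof of Theorem~\ref{t.rd}.}
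We may assume $r\ge1$. By Theorem~\ref{t.hubs} and Lemma~\ref{l.rd}, every finitely generated group satisfies
$$
\|u*F\|_2\le Cr^7N_\Gamma(cr^{-3})\,\|u\|_2\,\|F\|_2
$$
for $F$ supported in the ball of radius $r$. By Lemma~\ref{l.frag}, our hypothesis gives $N_\Gamma(cr^{-3})=O(r^{3d})$.
\qed

\medskip
The separator theorems of \cite{HMT2,AST,MTTV} and the monotonicity of the profile now give the following.

\begin{corollary}
A finitely generated group has rapid decay if it admits a regular map into one of the following:
\begin{enumerate}
\item the product of a hyperbolic group and a group of polynomial growth;
\item a bounded degree graph that excludes a finite minor;
\item the tangency graph of a sphere packing in some $\R^d$, of bounded degree.
\end{enumerate}
\end{corollary}

\noindent{\bf Remark:}
The power saving cannot be weakened to a logarithmic one. The lamplighter group $(\Z/2\Z)\wr\Z$ maps regularly into a product of two trees, so its profile is $O(n/\log n)$ \cite{BST}. It is amenable and has exponential growth, so it does not have rapid decay. The converse of Theorem~\ref{t.rd} fails too: a product of two nonabelian free groups has rapid decay and profile of order $n/\log n$.

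\medskip
We have not tried to optimize the exponent $3d+7$. For $\Z^d$ the best exponent is $d/2$.

\begin{question}
What is the best exponent in Theorem~\ref{t.rd}, as a function of $d$?
\end{question}

\section{Kazhdan groups}\label{s.T}

We will isolate an inequality that follows from a fixed point property, and then show that it forces large separation in any graph, with no symmetry assumed.

A {\it $1$-form} on $G$ is an antisymmetric function $\psi$ on directed edges. Its norms are computed over undirected edges. For a function $g$ on the vertices, put $dg(x,y)=g(y)-g(x)$. Orient each cycle of $G$ arbitrarily. Let $\delta_k\psi$ be the function that assigns to each cycle of length at most $k$ the sum of $\psi$ along it. Thus $\delta_kd=0$.

\medskip\noindent{\bf Definition.}
Let $1<p<\infty$. The graph $G$ has a {\bf $p$-gap} if there are $k$ and $C_1$ such that every finitely supported $1$-form $\psi$ can be written as
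\begin{equation}\label{e.gap}
\psi=dg+\rho,\qquad\|g\|_p\le C_1\|\psi\|_p,\qquad\|\rho\|_p\le C_1\|\delta_k\psi\|_p .
\end{equation}

\begin{theorem}\label{t.gap}
If an infinite connected graph $G$ of bounded degree has a $p$-gap, then $\sep_G(n)\ge c\,n^{1-1/p}/(\log n)^4$ for some $c>0$ and all $n\ge2$.
\end{theorem}

The proof has two steps. First we connect any two large parts of a given set by many short disjoint paths. Then we combine a few such systems of paths into one subgraph that is hard to halve.

\begin{lemma}\label{l.link}
Suppose that $G$ has a $p$-gap. There is a $\kappa\in(0,1)$ with the following property. Let $X$ be a set of $M\ge2$ vertices with diameter at most $D$, and put $\ell=8DM^{1/(p-1)}$. If $X=A\cup B$ is a partition with $|A|,|B|\ge M/5$, then there are at least $\kappa M$ edge-disjoint paths from $A$ to $B$, each of length less than $\ell$.
\end{lemma}

\begin{proof}
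Let $t$ be the maximum of $\sum_P(1-\mathrm{length}(P)/\ell)$ over all families of edge-disjoint paths from $A$ to $B$. Only paths shorter than $\ell$ are of use, so this is a minimum cost flow problem in a finite subgraph. It suffices to prove that $t\ge\kappa M$.

By the integrality and duality theorems for minimum cost flows \cite{FF}, there is a finitely supported function $y\ge0$ on the edges such that $\sum y=t$ and
$$
\sum_{e\in P}\big(y(e)+1/\ell\big)\ge1\qquad\text{for every path $P$ from $A$ to $B$.}
$$
Give each edge $e$ the length $y(e)+1/\ell$, and let $f$ be the distance from $A$, truncated at $1$. Then $f=0$ on $A$, $f=1$ on $B$, and $|df|\le\min\{1,y+1/\ell\}$. Put
$$
\psi=\mathrm{sign}(df)\,\big(|df|-1/\ell\big)_+ .
$$
This $1$-form is finitely supported, and
$$
\|\psi\|_\infty\le1,\qquad\|\psi\|_1\le t,\qquad\|df-\psi\|_\infty\le1/\ell .
$$

We bound $\delta_k\psi$ in two ways. Since $\delta_k\psi=\delta_k(\psi-df)$, we have $\|\delta_k\psi\|_\infty\le k/\ell$. Since each edge lies on at most $\Delta^k$ cycles of length at most $k$, we have $\|\delta_k\psi\|_1\le\Delta^kt$. So the decomposition (\ref{e.gap}) satisfies
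$$
\|g\|_p^p\le C_2\,t,\qquad\|\rho\|_p^p\le C_2\,t/\ell^{p-1},
$$
where $C_2$ depends only on $C_1,k,p$ and $\Delta$.

Suppose that $t<\kappa M$. If $4^pC_2\kappa\le1/5$, then fewer than $M/5$ vertices have $|g|>1/4$. So there are $a\in A$ and $b\in B$ with $|g(a)|,|g(b)|\le1/4$. Sum the identity $df=(df-\psi)+dg+\rho$ along a geodesic of $G$ from $a$ to $b$. By H\"older's inequality,
$$
1\le\frac D\ell+\frac12+D^{1-1/p}\|\rho\|_p\le\frac18+\frac12+\Big(C_2\kappa M\Big(\frac D\ell\Big)^{p-1}\Big)^{1/p}\le\frac58+(C_2\kappa)^{1/p}.
$$
The last term is less than $1/4$ by the choice of $\kappa$, a contradiction.
\end{proof}

The second step is the cut-matching game of Khandekar, Rao and Vazirani \cite{KRV}, with the entropy argument of \cite{KKOV}. We include the proof of the version we need. Say that $Z$ {\it halves $X$ in $Y$} if every component of $Y-Z$ contains at most $|X|/2$ vertices of $X$.

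\begin{lemma}\label{l.game}
Let $X$ be a set of $M\ge2$ vertices, and let $\ell\ge1$ and $0<\kappa<1$. Suppose that the two sides of every partition of $X$ into parts of size at least $M/5$ are joined by at least $\kappa M$ edge-disjoint paths of length less than $\ell$. Then there is a subgraph $Y\supset X$ with $|Y|\le CM\ell\log M$, in which no set of at most $cM/\log M$ vertices halves $X$. Here $c,C>0$ depend only on $\kappa$ and $\Delta$.
\end{lemma}

\begin{proof}
Put $\beta=\kappa/(2\Delta)$, $N=\lfloor8\beta^{-1}\log M\rfloor+1$ and $z=\beta M/(8\Delta N)$. Note that $z\le M/10$. Begin with the edgeless graph $Y=X$, and play at most $N$ rounds as follows.

If no set of size at most $z$ halves $X$ in $Y$, stop. Otherwise let $Z$ be such a set. Some union of components of $Y-Z$ meets $X$ in a set $A$ with $M/5\le|A|\le M/2$. Indeed, either one component contains at least $M/5$ points of $X$, or we can add components one at a time. Put $B=X\setminus A$, and take the paths from $A$ to $B$ given by the hypothesis. Each vertex is an end of at most $\Delta$ of them. So we can choose at least $\beta M$ of them whose pairs of ends form a matching between $A$ and $B$. Add these paths to $Y$.

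It is enough to show that $N$ rounds cannot be completed. Attach to each $x\in X$ a probability measure $\pi_x$ on $X$, initially the unit mass at $x$. In each round, replace the measures of the two members of each matched pair by their average. The total entropy $\Phi=\sum_x\mathrm{Ent}(\pi_x)$ lies in $[0,M\log M]$, and averaging never decreases it.

Consider a round, with its sets $Z,A,B$. If a pair matched in an earlier round has one end in $A$ and the other in $B$, then its path meets $Z$. The paths of each round are edge-disjoint, so there are at most $N\Delta z=\beta M/8$ such pairs. The sum
$$
\sum_{a\in A}\pi_a(B)+\sum_{b\in B}\pi_b(A)
$$
was initially zero. It changed only when such a pair was averaged, and then by at most $1$. So at most $\beta M/2$ of its terms now exceed $1/4$.

Hence at least $\beta M/2$ pairs $(a,b)$ of the new matching satisfy $\pi_a(A)\ge3/4$ and $\pi_b(A)\le1/4$. For such a pair, $\pi_a$ and $\pi_b$ are each at total variation distance at least $1/4$ from their average. The entropy gained by averaging is the sum of their relative entropies with respect to the average. By Pinsker's inequality this is at least $1/4$. So each round increases $\Phi$ by at least $\beta M/8$, and fewer than $N$ rounds are completed.
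\end{proof}

\noindent{\bf Proof of Theorem~\ref{t.gap}.}
Apply (\ref{e.gap}) to $\psi=d1_S$, where $S$ is finite. Then $\rho=0$, and $g=1_S$ because $G$ is infinite and connected. So $|S|$ is at most $C_1^p$ times the number of edges leaving $S$. It follows that balls grow exponentially. Thus for every $M\ge2$ there is a set $X$ of $M$ vertices with diameter $O(\log M)$.

Lemmas~\ref{l.link} and~\ref{l.game} give a subgraph $Y$ with
$$
|Y|\le CM^{p/(p-1)}(\log M)^2,
$$
in which $X$ cannot be halved by $cM/\log M$ vertices.

On the other hand, suppose that $|Y|\le n$. As long as some component contains more than half of $X$, delete at most $\sep_G(n)$ vertices so as to halve that component. This ends after at most $\log_2n$ steps. Hence
$$
\sep_G(n)\log_2n\ge cM/\log M .
$$
For large $n$, take $M$ to be a small constant multiple of $(n/\log^2n)^{1-1/p}$, rounded to an integer. This gives the theorem. Small $n$ are absorbed in the constant, since $\sep_G\ge1$.
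\qed

\medskip
It remains to produce a gap. The first lemma is a standard use of ultralimits, in the spirit of Shalom \cite{Sh}. The second is a form of the observation of Fisher and Margulis that property (T) persists for $p$ slightly above $2$; see \cite{BFGM}.

\begin{lemma}\label{l.fix}
Let $\Gamma$ be infinite and finitely generated. If every affine isometric action of $\Gamma$ on an $L^p$ space has a fixed point, then its Cayley graph has a $p$-gap.
\end{lemma}

\begin{proof}
Given a $1$-form $\psi\in\ell^p$, define for each generator $s$ an affine isometry of $\ell^p(\Gamma)$ by
$$
(\alpha_sg)(x)=g(xs)-\psi(x,xs).
$$
Then $\alpha_sg-g$ is the function $x\mapsto(dg-\psi)(x,xs)$. If a word $w=s_1\cdots s_j$ represents the identity, then $\alpha_{s_1}\cdots\alpha_{s_j}$ is a translation. The translation vector at $x$ is minus the sum of $\psi$ along the closed walk that spells $w$ from $x$. This walk decomposes into backtracks and cycles of length at most $j$. So for all $k\ge j$ the vector has norm at most $C_w\|\delta_k\psi\|_p$, where $C_w$ depends only on $w$.

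If $\psi$ lies in the closure of $d\ell^p(\Gamma)$, then $\delta_k\psi=0$ for all $k$. The $\alpha_s$ then define an action of $\Gamma$, and a fixed point solves $dg=\psi$. So $d$ has closed range. It is injective on $\ell^p(\Gamma)$, because $\Gamma$ is infinite. Hence $\|g\|_p\le C\|dg\|_p$.

Next we claim that $\dist(\psi,d\ell^p)\le k\|\delta_k\psi\|_p$ for some $k$ and all $\psi$. Otherwise, after rescaling and subtracting elements of $d\ell^p$, we find forms $\psi_k$ with
$$
\dist(\psi_k,d\ell^p)=1,\qquad\|\psi_k\|_p\le2,\qquad\|\delta_k\psi_k\|_p\le1/k .
$$
An ultrapower of $\ell^p(\Gamma)$ along a nonprincipal ultrafilter is an $L^p$ space \cite{DK}. The isometries defined by the $\psi_k$ induce affine isometries of it, and these satisfy every relation of $\Gamma$. A fixed point is represented by a bounded sequence $g_k$ with $\|dg_k-\psi_k\|_p\to0$ along the ultrafilter. This is impossible, and the claim follows.

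Given $\psi$, choose $g$ with $\|\psi-dg\|_p\le2\dist(\psi,d\ell^p)$, and put $\rho=\psi-dg$. Then $\|\rho\|_p\le2k\|\delta_k\psi\|_p$ and $\|g\|_p\le C\|dg\|_p\le3C\|\psi\|_p$.
\end{proof}

\begin{lemma}\label{l.open}
A bounded degree graph with a $2$-gap has a $p$-gap for some $p>2$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_k$, and let $L=dd^*+\delta^*\delta$. The operators $d$, $\delta$ and their adjoints are bounded on every $\ell^p$. By (\ref{e.gap}), for finitely supported $\psi$,
$$
\|\psi\|_2^2=\langle d^*\psi,g\rangle+\langle\psi,\rho\rangle\le C_1\|\psi\|_2\big(\|d^*\psi\|_2+\|\delta\psi\|_2\big).
$$
Thus $L\ge1/(2C_1^2)$ on $\ell^2$, and $I-\eta L$ has norm less than $1$ on $\ell^2$ for small $\eta>0$. It is bounded on $\ell^\infty$. By Riesz--Thorin it has norm less than $1$ on $\ell^p$ for some $p>2$. So $L$ is invertible on this $\ell^p$. Since $\delta d=0$, the operator $L$ commutes with $dd^*$, and
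$$
\psi=d\big(d^*L^{-1}\psi\big)+L^{-1}\delta^*(\delta\psi).
$$
This is a decomposition of the form (\ref{e.gap}).
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t.kazhdan}.}
Part 2 follows from Lemma~\ref{l.fix} and Theorem~\ref{t.gap}. If $\Gamma$ has property (T), then every affine isometric action on a Hilbert space has a fixed point, by Delorme's theorem \cite{BHV}. Lemmas~\ref{l.fix} and~\ref{l.open} give a $p$-gap for some $p>2$. Theorem~\ref{t.gap} then gives part 1 for any $\epsilon<1/2-1/p$.
\qed

\medskip\noindent{\bf Remark:}
The exponent in Theorem~\ref{t.gap} is the right one for real hyperbolic spaces. For $d\ge2$, a cocompact lattice acting on $\HH^{d+1}$ has profile of order $n^{1-1/d}$ \cite{BST}. By Pansu's computation of $L^p$-cohomology \cite{Pa}, it has a $p$-gap for every $1<p<d$.

\begin{question}
Are there infinite Kazhdan groups with profile $O(n^\alpha)$ for $\alpha$ arbitrarily close to $1/2$?
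\end{question}

The actions given by Theorem~\ref{t.kazhdan} for groups with small separation have no fixed point, but our proof does not show that they are proper.

\begin{question}
Does every group with strongly sublinear separation act properly on some $L^p$ space? Does a profile $O(n^\alpha)$ with $\alpha<1/2$ imply the Haagerup property?
\end{question}

\section{Harmonic functions}\label{s.harm}

Transient planar graphs of bounded degree carry nonconstant bounded harmonic functions \cite{BS}. So do transient graphs with bounded separation \cite{BST}. Question~1.2 of \cite{BST} asks whether some weaker separation condition suffices when the spectral radius is less than $1$. The nonamenable Liouville graph of Benjamini and Kozma \cite{BK} contains expanders, and so does not decide this. We show that no unbounded bound on the profile suffices.

\begin{theorem}\label{t.harm}
Let $\varphi\ge2$ be nondecreasing and unbounded. There is an infinite connected graph $G$, with degrees at most $4$ and spectral radius less than $1$, such that $\sep_G\le\varphi$ and every harmonic function on $G$ is constant.
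\end{theorem}

The graph is a binary tree in which every bit is forgotten a long time after it is chosen.

\begin{proof}
Choose integers $0=t_0<t_1<t_2<\cdots$ whose gaps $g_j=t_j-t_{j-1}$ are increasing and satisfy $g_j\ge2$ and $\varphi(g_j)\ge2^j$. For $t\ge0$ let
$$
I_t=\{j\ge1:\ j\le t<t_j\}.
$$
The vertices of $G$ at level $t$ are the functions $I_t\to\{0,1\}$. Vertices at levels $t$ and $t+1$ are adjacent if they agree on $I_t\cap I_{t+1}$. Call the levels $t_1,t_2,\dots$ {\it special}. Each vertex has two neighbours on the next level. A vertex at level $t\ge1$ has two neighbours on the previous level if $t$ is special, and one otherwise.

Send a flow along each edge from level $t$ to level $t+1$, of size $3/2$ if $t$ is special and of size $1$ otherwise. No two consecutive levels are special, so the net outflow at every vertex is at least $1/2$. Hence at least $|S|/3$ edges leave any finite set $S$. By Cheeger's inequality the spectral radius is less than $1$.

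Let $u$ be harmonic. Flipping the bit $j$ wherever it is present is an automorphism $\sigma_j$ of $G$, and it fixes all vertices at levels $t_j$ and beyond. So $u-u\circ\sigma_j$ is harmonic and finitely supported. By the maximum principle it vanishes. The $\sigma_j$ together act transitively on each level, so $u$ depends only on the level. Harmonicity at the root gives the same value on levels $0$ and $1$. By induction on the level, $u$ is constant.

Finally, we bound the profile. It suffices to consider a connected subgraph $H$ with at most $n$ vertices. Its levels form an interval of at most $n$ integers. Let $J$ be the set of $j\ge1$ for which $t_j$ lies in this interval. Erase the bits indexed by $J$. No other bit is forgotten within the interval, so this maps $H$ into a forest, taking edges to edges, with fibres of size at most $2^{|J|}$. Weight each vertex of the forest by the size of its fibre in $H$. Deleting the fibre over a weighted centroid halves $H$. So $\cut(H)\le2^{|J|}$.

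If $|J|\le1$, this is at most $\varphi(n)$. If $|J|=j\ge2$, the interval contains $t_{i-1}$ and $t_i$ for some $i\ge j$. Then $n\ge g_j$, and again $\varphi(n)\ge2^{|J|}$.
\end{proof}

In particular, the gap in Theorem~\ref{t.gap} cannot be replaced by nonamenability together with the absence of harmonic functions of finite energy. For groups this may still be possible, but we have not been able to prove it.

\begin{question}
Does every nonamenable group with profile $O(n^\alpha)$, $\alpha<1/2$, have a nonconstant harmonic function of finite energy, that is, positive first $\ell^2$-Betti number?
\end{question}

\end{document}
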